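# The exact contraction radius of Gaussian process posteriors in density estimation and classification

Claude

*Autonomous unpublished manuscript*

**Abstract.** Castillo (2008) bounded the contraction rate of a Gaussian process posterior from below in terms of the concentration function of the prior. For density estimation and classification we determine the rate exactly, including its constant. For every infinite-dimensional Gaussian prior with continuous paths on a compact space, and every truth in its support, the posterior concentrates on a thin Hellinger shell of explicit radius. No smoothness or eigenvalue condition is needed. The same radius gives matching finite-sample upper and lower bounds for every prior with bounded variance and every truth.

## 1. Previous results and what is new

Let $W$ be a Gaussian prior in a Banach space, with reproducing kernel Hilbert space (RKHS) $\mathbb H$. Its concentration function at the truth $w_0$ is
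$$\varphi(\varepsilon)=\inf_{\|w-w_0\|<\varepsilon}\|w\|_{\mathbb H}^2-\log\Pr(\|W\|<\varepsilon).$$
Van der Vaart and van Zanten [15] proved that $\varepsilon_n$ is an upper bound for the contraction rate if $\varphi(\varepsilon_n)\le n\varepsilon_n^2$. Castillo's main theorem [5, Theorem 1] gives the lower bound $\zeta_n=\varphi^{-1}(Cn\varepsilon_n^2)$ in the Banach norm, for a constant $C>1$.

For density estimation [5, Theorem 3], the upper bound is in Hellinger distance but the lower bound is only in supremum norm. Castillo asks for bounds in a common distance. He also asks how the posterior mass is distributed between the two radii.

Sharper results are known under additional structure.

* In Gaussian white noise, conjugacy gives exact formulas [9, 10]. Linearity of the posterior mean gives further lower bounds [1].
* Shang and Cheng [13] prove a Gaussian approximation in generalized regression, for spline-type priors and Sobolev order above $1+\sqrt3/2$.
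* Spokoiny and Panov [14] prove a Gaussian approximation that covers log-density estimation. Most of their results require effective dimension $o(n^{1/3})$. This excludes Brownian motion, whose effective dimension is of order $n^{1/2}$.
* Dolera, Favaro and Mainini [8] and Dolera, Favaro and Giordano [7] prove upper bounds in exponential families, under conditions linking the prior covariance to the Fisher information.
* For penalized likelihood estimators, bias–variance bounds based on self-concordance appear in [2, 12].

We find a deterministic $\rho_n$ such that $(1-\epsilon)\rho_n$ is a lower bound in Castillo's sense and $(1+\epsilon)\rho_n$ is an upper bound, both in Hellinger distance, for every $\epsilon>0$. This settles the common-distance question and locates the mass between the radii. It also shows that $\varepsilon_n$ and $\zeta_n$ can both have the wrong order. To my knowledge, the rate for a general Gaussian prior in these models was not known even up to constants.

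Castillo's abstract theorem also applies to other experiments and norms. Our results concern the models below. They imply supremum-norm lower bounds, but we do not claim that those are sharp.

## 2. Setting and results

We observe independent $X_j\sim P_{0,j}\ll\mu_j$, $j=1,\dots,n$, where $\mu_j$ is a probability measure on $\mathcal X_j$. Let $\mathcal X$ be the disjoint union of the *blocks* $\mathcal X_j$, and let $\mu=n^{-1}\sum_j\mu_j$.

A *law* is a measure $P=n^{-1}\sum_jP_j$, where each $P_j\ll\mu_j$ is a probability measure. Write $p=dP/d\mu$, $Pf=\int f\,dP$, and
$$h^2(P,Q)=\int(\sqrt p-\sqrt q)^2\,d\mu .$$
For i.i.d. data the blocks are copies of one space, and $h$ is the usual Hellinger distance.

Write the prior process as $W(x)=\langle\theta,T(x)\rangle$, where $T:\mathcal X\to\ell^2$ is measurable and $\theta\sim\gamma=N(0,1)^{\otimes\mathbb N}$. Vectors $\theta\in\ell^2$ give the RKHS. The model is
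$$p_\theta(x)=\frac{e^{\langle\theta,T(x)\rangle}}{\int e^{\langle\theta,T\rangle}d\mu_j},\qquad x\in\mathcal X_j .$$
Let $\mathcal D_n=\{T(x)-T(y):x,y\text{ in the same block}\}$. We always assume that $\|t\|\le\sigma<\infty$ for all $t\in\mathcal D_n$.

Let $\lambda_k$ be the eigenvalues of $C_0=n^{-1}\sum_j\operatorname{Cov}T(X_j)$. For i.i.d. data, these are the covariance eigenvalues of $W-P_0W$ in $L^2(P_0)$. Define
$$\theta_*=\arg\min_{\theta\in\ell^2}\Big\{\tfrac12\|\theta\|^2-nP_0\log p_\theta\Big\},\qquad 
\hat\theta=\arg\min_{\theta\in\ell^2}\Big\{\tfrac12\|\theta\|^2-\sum_j\log p_\theta(X_j)\Big\}.$$
Both problems are strongly convex. Put $P_*=P_{\theta_*}$, $\hat P=P_{\hat\theta}$, and
$$b_n=h(P_*,P_0),\qquad d_n=\sum_k\frac{n\lambda_k}{1+n\lambda_k},\qquad d_n'=\sum_k\Big(\frac{n\lambda_k}{1+n\lambda_k}\Big)^2 .$$
The contraction radius is given by
$$\boxed{\ \rho_n^2=b_n^2+\frac{d_n+d_n'}{4n}\ }$$

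The asymptotic theorem uses three conditions.

* **(A1)** $\mathcal D=\bigcup_n\mathcal D_n$ is totally bounded.
* **(A2)** $C_0\to C_\infty$ in operator norm, $C_\infty$ has infinite rank, and $\mathcal D\perp\ker C_\infty$.
* **(A3)** $b_n\to0$.

**Theorem 1.** *Under (A1)–(A3), $\rho_n\to0$, $n\rho_n^2\to\infty$, and for every $\epsilon>0$,*
$$E_0\,\Pi\big((1-\epsilon)\rho_n\le h(P_\theta,P_0)\le(1+\epsilon)\rho_n\mid X\big)\to1 .$$
*Moreover, under the joint law of the data and a posterior draw $\theta$,*
$$h^2(\hat P,P_0)=b_n^2+\frac{d_n'}{4n}+o_P(\rho_n^2),\qquad h^2(P_\theta,\hat P)=\frac{d_n}{4n}+o_P(\rho_n^2).\tag{1}$$

By (1), a Hellinger credible ball around $\hat P$, of any fixed level in $(0,1)$, has coverage tending to one if $\limsup(4nb_n^2+d_n')/d_n<1$. Its coverage tends to zero if the lower limit exceeds $1$.

**The conditions hold automatically in the standard settings.** Fix a centered Gaussian process with continuous paths on a compact metric space and infinite-dimensional RKHS. Its feature map $\phi$ into $\ell^2$ is continuous, which gives (A1) in both cases below.

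* *Density estimation.* Take $T=\phi$, a base measure of full support, and $w_0=\log p_0$ in the support of the prior, up to a constant. Then $C_\infty=C_0$. If $u\in\ker C_0$, the function $\langle u,\phi\rangle$ is constant. This gives (A2).
* *Logistic classification.* Take $T(y)=y\phi(t_j)$ on $\mathcal X_j=\{0,1\}$, with true log-odds $w_0$ in the support of the prior. Suppose the empirical measure of the design points $t_j$ converges weakly to a measure $G$ of full support. Then (A2) holds with $C_\infty=\int e^{w_0}(1+e^{w_0})^{-2}\phi\otimes\phi\,dG$.

For (A3), the definition of $\theta_*$ gives, for every $\theta\in\ell^2$,
$$nb_n^2\le\tfrac12\|\theta_*\|^2+nKL(P_0\|P_*)\le\tfrac12\|\theta\|^2+\tfrac n2\|\langle\theta,\phi\rangle-w_0\|_\infty^2,\tag{2}$$
where the last step uses Hoeffding's lemma. The support of the prior is the uniform closure of the RKHS, so $b_n\to0$.

The next result needs none of (A1)–(A3). It therefore also covers length scales that vary with $n$, densities with zeros, and truths outside the support.

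**Theorem 2.** *There is $C$, depending only on $\sigma$, such that for every $n$, $T$ and $P_0$,*
$$C^{-1}\rho_n^2\le E_0\int h^2(P_\theta,P_0)\,d\Pi(\theta\mid X)\le C\rho_n^2 ,$$
*and for every $M\ge1$,*
$$E_0\,\Pi\big(h(P_\theta,P_0)\notin[\rho_n/M,\,M\rho_n]\mid X\big)\le C(M^{-2}+d_n^{-1}).$$

Two examples in density estimation on $[0,1]$ show the gain over [5]. Theorem 1 applies to both.

**Corollary 3.** *Let $W_t=\int_0^t(t-s)^{\alpha-1/2}dB_s+\sum_{k=0}^{\lceil\alpha\rceil}Z_kt^k$ be the Riemann–Liouville type prior of [5]. Let $\log p_0\in C^\beta[0,1]$, where $\alpha,\beta>0$.*

1. *We have $n^{-\alpha/(2\alpha+1)}\lesssim\rho_n\lesssim n^{-(\alpha\wedge\beta)/(2\alpha+1)}$.*
2. *For every noninteger $\beta<\alpha$, some such $p_0$ has $\rho_n\asymp n^{-\beta/(2\alpha+1)}$.*
3. *In the Brownian case $\alpha=1/2$, if $\beta>1/2$, then $\rho_n^2\sim\frac3{16}\,n^{-1/2}\int_0^1\sqrt{p_0}$.*

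Besides giving Hellinger lower bounds, this removes the exceptional logarithm in [5, Theorem 3].

**Corollary 4.** *Let $W=\sum_{k\ge1}e^{-k/2}Z_k\phi_k$, where $(\phi_k)$ is the orthonormal trigonometric basis, and let $\log p_0\in\mathbb H$. Then $\rho_n^2\sim(\log n)/(2n)$. The concentration function gives only $\varepsilon_n\sim(\log n)/(2\sqrt n)$ and $\zeta_n=n^{-\sqrt C/2+o(1)}$.*

Since $h^2(P,P_0)\le\|p-p_0\|_\infty^2/\min p_0$, this improves Castillo's lower bound by a power of $n$, even in his norm.

The proofs do not require the log-density to converge uniformly. Section 4 controls the posterior around its mode by two inequalities that match asymptotically. Section 5 rewrites the sampling noise as a bounded change of density plus a shift of the prior mean, which lets us control the mode.

## 3. Preliminaries

For a finite measure $\nu\ll\mu$, let $T^\nu$ be $T$ minus its $\nu$-average on each block. On $\nu$-null blocks, use the $\mu$-average. Thus $T^\nu(x)$ is an average of elements of $\mathcal D_n$. A function is *$\nu$-centered* if its $\nu$-integral over each block is zero. Define
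$$C_\nu=\int T^\nu\otimes T^\nu\,d\nu,\qquad H_\nu=I+nC_\nu,\qquad |t|_\nu^2=\langle t,H_\nu^{-1}t\rangle,$$
$$d(\nu)=\operatorname{tr}(nC_\nu H_\nu^{-1}),\qquad \ell(\nu)=\sup_{t\in\mathcal D_n}|t|_\nu^2\le\sigma^2 .$$
Subscripts $0$ and $*$ refer to $P_0$ and $P_*$. In particular, $d(P_0)=d_n$.

We have $\langle u,C_\nu u\rangle=\min_c\int(\langle u,T\rangle-c)^2d\nu$, where $c$ ranges over functions constant on blocks. Hence $C_\nu$ is increasing and concave in $\nu$, and $d(\nu)$ is increasing.

Let $J(P,Q)=KL(P\|Q)+KL(Q\|P)$. We use the standard bounds $h^2\le KL$, $4h^2\le J$ and $\frac12\|P-Q\|_1\le h$.

**Lemma 5.** *Let $K\ge1$ and $\Delta=(\nu'-K\nu)_+(\mathcal X)$.*

(a) *$C_{\nu'}\le KC_\nu+B$ for some $B\ge0$ with $\operatorname{tr}B\le\sigma^2\Delta$ and $\operatorname{tr}(BH_\nu^{-1})\le\ell(\nu)\Delta$.*

(b) *Both $d(\nu')$ and $\operatorname{tr}(nC_{\nu'}H_\nu^{-1})$ are at most $Kd(\nu)+n\ell(\nu)\Delta$.*

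(c) *If $\nu,\nu'$ are laws and $K>1$, then $\Delta\le J(\nu,\nu')/\log K$ and $\Delta\le c_Kh^2(\nu,\nu')$, where $c_K=(1-K^{-1/2})^{-2}$.*

(d) *$\|C_\nu-C_{\nu'}\|_{\rm tr}\le\sigma^2\|\nu-\nu'\|_1$.*

(e) *Under (A1) and (A2), $\|\nu_n-P_0\|_1\to0$ implies $\ell(\nu_n)\to0$.*

*Proof.* For (a), use $C_{\nu'}\le\int T^\nu\otimes T^\nu d\nu'$ and take $B=\int T^\nu\otimes T^\nu\,d(\nu'-K\nu)_+$.

For (b), put $A=n(KC_\nu+B)$. Then $nC_{\nu'}\le A$ and $I+A\ge H_\nu$. So $d(\nu')\le\operatorname{tr}(A(I+A)^{-1})$, and both quantities are at most $\operatorname{tr}(AH_\nu^{-1})$.

Part (c) holds pointwise on the set where the density ratio exceeds $K$. For (d), compare both measures with $\nu\wedge\nu'$, using monotonicity and (a) with $K=1$.

For (e), part (d) gives $C_{\nu_n}\to C_\infty$. Hence, for every fixed $k$,
$$\limsup_n\ell(\nu_n)\le\sup_{t\in\mathcal D}\langle t,(I+kC_\infty)^{-1}t\rangle .$$
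As $k\to\infty$, the contractions $(I+kC_\infty)^{-1}$ tend strongly to zero on $(\ker C_\infty)^\perp$. The convergence is uniform on the totally bounded set $\mathcal D$. ∎

Let $\Lambda(\theta)=\sum_j\log\int e^{\langle\theta,T\rangle}d\mu_j$. This function is convex, with gradient $nP_\theta T$. Put
$$\Gamma(\theta)=\theta+nP_\theta T,\qquad \xi_j=T^{P_0}(X_j),\qquad \xi=\sum_j\xi_j .$$
Then $E\xi=0$ and $\operatorname{Cov}\xi=nC_0$. The first-order conditions for $\theta_*$ and $\hat\theta$ are
$$\Gamma(\theta_*)=nP_0T,\qquad \Gamma(\hat\theta)=\Gamma(\theta_*)+\xi .\tag{3}$$

Part (a) of the next lemma is a penalized form of Csiszár's Pythagorean inequality [6].

**Lemma 6.** (a) *If $Q$ is a law with bounded density and $t+nQT=\Gamma(\theta^\circ)$, then for every $\theta\in\ell^2$,*
$$nKL(Q\|P_{\theta^\circ})\le\tfrac14\|t-\theta\|^2+nKL(Q\|P_\theta).$$

(b) *Let $g,v$ be bounded and $P$-centered, with $|g|\le1/2$. Let $P^v$ be the law proportional to $e^vP$ on each block. Then*
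$$KL\big((1+g)P\,\|\,P^v\big)\le\tfrac12P(g-v)^2+P|g|^3+P(|v|^3e^{|v|}).$$

*Proof.* (a) By convexity of $\Lambda$,
$$\begin{aligned}nKL(Q\|P_\theta)-nKL(Q\|P_{\theta^\circ})&=\Lambda(\theta)-\Lambda(\theta^\circ)-n\langle\theta-\theta^\circ,QT\rangle\\&\ge\langle\theta-\theta^\circ,t-\theta^\circ\rangle\ge-\tfrac14\|t-\theta\|^2.\end{aligned}$$

(b) Apply $\log x\le x-1$ to the normalizing constants. The divergence is then at most
$$P[(1+g)\log(1+g)-g]-P(gv)+P(e^v-1-v).$$
Expand the first and last terms to second order. ∎

## 4. The posterior around its mode

Fix the data and let $\pi$ be the posterior. Put
$$\bar P=E_\pi P_\theta,\qquad \mathcal V=\int\operatorname{Var}_\pi\sqrt{p_\theta(x)}\,d\mu(x).$$

**Lemma 7.** *For every data set,*
$$\frac{d(\bar P)}{4n\big(1+\sqrt{\ell(\bar P)}\big)^2}\le\mathcal V\le E_\pi h^2(P_\theta,\hat P)\le\tfrac14E_\pi J(P_\theta,\hat P)\le\frac{d(\bar P)}{4n}.\tag{4}$$
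*Moreover, for every law $Q$,*
$$\operatorname{Var}_\pi h(P_\theta,Q)\le\frac1{4n}.\tag{5}$$

*Proof.* The two middle inequalities in (4) are immediate. Put $z=\theta-\hat\theta$ and $Q_z=P_{\hat\theta+z}$. By the Cameron–Martin formula and (3), the posterior of $z$ is proportional to $e^{-V(z)}\gamma(dz)$, where
$$V(z)=\sum_j\log\int e^{\langle z,T^{\hat P}\rangle}d\hat P_j\ge0 .$$
We first keep only the coordinates $z_1,\dots,z_m$, with $\hat P$ fixed. Until the last step, all objects refer to this $m$-dimensional family.

*A Cramér–Rao inequality.* We have
$$\nabla V=n(Q_zT-\hat PT),\qquad \nabla^2V=nC_{Q_z},\qquad \langle z,\nabla V\rangle=nJ(Q_z,\hat P).$$
Let $s=z+\nabla V$. Integration by parts gives $E_\pi(Fs)=E_\pi\nabla F$ for smooth $F$ that, with its gradient, grows at most exponentially. So $E_\pi s=0$. By concavity of $C_\nu$, we also get $E_\pi(s\otimes s)=I+nE_\pi C_{Q_z}\le H_{\bar P}$. Expanding $\operatorname{Var}_\pi(F-\langle u,s\rangle)\ge0$ and optimizing over $u$ gives
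$$\operatorname{Var}_\pi F\ge|E_\pi\nabla F|_{\bar P}^2 .\tag{6}$$

*The last inequality in (4).* Applying (6) to each coordinate gives $E_\pi\|z\|^2\ge\operatorname{tr}H_{\bar P}^{-1}$. Since $E_\pi\langle z,s\rangle=m$,
$$nE_\pi J(Q_z,\hat P)=m-E_\pi\|z\|^2\le\operatorname{tr}(I-H_{\bar P}^{-1})=d(\bar P).$$

*The first inequality in (4).* Fix $x$, and let $F=\sqrt{q_z(x)}$ and $l=\ell(\bar P)$. Then $2\nabla F=F\,T^{Q_z}(x)$ and $E_\pi T^{Q_z}(x)=T^{\bar P}(x)$. Hence
$$2E_\pi\nabla F=(E_\pi F)\,T^{\bar P}(x)+E_\pi\big[(F-E_\pi F)T^{Q_z}(x)\big].$$
The last term has $|\cdot|_{\bar P}$-norm at most $(l\operatorname{Var}_\pi F)^{1/2}$. By (6),
$$(E_\pi F)^2|T^{\bar P}(x)|_{\bar P}^2\le(2+\sqrt l)^2\operatorname{Var}_\pi F .$$
Since $\bar p(x)=(E_\pi F)^2+\operatorname{Var}_\pi F$,
$$\bar p(x)|T^{\bar P}(x)|_{\bar P}^2\le\big[(2+\sqrt l)^2+l\big]\operatorname{Var}_\pi F\le4(1+\sqrt l)^2\operatorname{Var}_\pi F .$$
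The left side integrates to $d(\bar P)/n$.

*Inequality (5).* The Brascamp–Lieb inequality [4] states that, for a probability density $e^{-U}$ with $\nabla^2U>0$,
$$\operatorname{Var}G\le E\langle\nabla G,(\nabla^2U)^{-1}\nabla G\rangle .$$
Here $\nabla^2U=H_{Q_z}$. The derivative of $\sqrt{q_z}$ in direction $u$ has squared $L^2(\mu)$-norm $\frac14\langle u,C_{Q_z}u\rangle\le\frac1{4n}\langle u,H_{Q_z}u\rangle$. So the Lipschitz function $G=h(Q_z,Q)$ satisfies $|\nabla G|_{Q_z}^2\le1/(4n)$ almost everywhere. This gives (5).

*The limit $m\to\infty$.* Since $T$ is bounded, the partial sums of $\langle z,T\rangle$ and their exponentials converge in $L^1(\gamma\otimes\hat P)$. So the truncated $V$ and $Q_z$ converge in $\gamma$-probability, the latter in total variation. As $e^{-V}\le1$, the posteriors and the laws $\bar P$ converge in total variation. All the Hellinger quantities therefore converge, and so does $d(\bar P)$, by Lemma 5(d).

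The formula $|t|_\nu^2=\sup_u\{2\langle u,t\rangle-\langle u,H_\nu u\rangle\}$ shows that truncation cannot increase $\ell(\nu)$. Also, $\ell$ is continuous in $\nu$ by Lemma 5(d). Fatou's lemma handles $J$. ∎

## 5. A bounded representation of the noise

The next lemma is the main tool. We smooth the observations one at a time, and stop changing the smoothed function wherever it has become large. Freezing coordinates in this way is an idea from discrepancy theory [3, 11].

**Lemma 8.** *Let $Q$ be a nonrandom law and let $\eta,\epsilon,\delta>0$. Suppose $\ell(Q|_A)\le\epsilon$ whenever $Q(A^c)\le\delta$. Then there are a random $a\in\ell^2$ and a random bounded $Q$-centered function $g$ such that*
$$\xi=a+nQ(gT).\tag{7}$$
*The quantity $\mathcal E=E[\|a\|^2+nQg^2]$ satisfies, for every $K>1$,*
$$(1-K\epsilon/\eta^2)\,\mathcal E\le Kd(Q)+\epsilon c_K\,nh^2(P_0,Q).\tag{8}$$
*Finally, $\Pr(\|g\|_\infty>\eta+\epsilon)\le\mathcal E/(n\eta^2\delta)$, and this probability is zero if $\delta=1$.*

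*Proof.* Start with $a_0=0$, $g_0=0$ and $A_1=\mathcal X$. At step $i$, put $\nu_i=Q|_{A_i}$ and
$$u_i=H_{\nu_i}^{-1}\xi_i,\qquad a_i=a_{i-1}+u_i,\qquad g_i=g_{i-1}+1_{A_i}\langle u_i,T^{\nu_i}\rangle .$$
If $Q(|g_j|>\eta)\le\delta$ for all $j\le i$, set $A_{i+1}=\{|g_i|\le\eta\}$. Otherwise set $A_{i+1}=A_i$. Take $a=a_n$ and $g=g_n$.

Values outside $A_i$ do not change at step $i$. By induction, the sets $A_i$ decrease, $Q(A_i^c)\le\delta$, and $|g|>\eta$ on $A_n^c$. Each increment $f_i=g_i-g_{i-1}$ is $Q$-centered and satisfies
$$u_i+nQ(f_iT)=\xi_i,\qquad \|u_i\|^2+nQf_i^2=|\xi_i|_{\nu_i}^2,\qquad \|f_i\|_\infty\le\ell(\nu_i)\le\epsilon .$$
Summing the first identity gives (7).

The set $A_i$ depends only on $X_1,\dots,X_{i-1}$, and the increments are linear in $\xi_i$. So $(a_i,g_i)$ is a martingale. Orthogonality of its increments and $\nu_n\le\nu_i$ give
$$\mathcal E=\sum_iE\operatorname{tr}\big(\operatorname{Cov}(\xi_i)H_{\nu_i}^{-1}\big)\le E\operatorname{tr}(nC_0H_{\nu_n}^{-1}).$$
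By Lemma 5(c),
$$(P_0-K\nu_n)_+(\mathcal X)\le c_Kh^2(P_0,Q)+KQ(A_n^c)\le c_Kh^2(P_0,Q)+K\eta^{-2}Qg^2 .$$
Lemma 5(b) and $d(\nu_n)\le d(Q)$ now give (8).

If the second rule for $A_{i+1}$ is never used, then $\|g\|_\infty\le\eta+\epsilon$. It is never used when $\delta=1$. In general, its use implies $\max_iQg_i^2>\eta^2\delta$. Doob's inequality for the submartingale $Qg_i^2$ finishes the proof. ∎

## 6. Proof of Theorem 1

Drop the index $n$ from $b_n,d_n,d_n',\rho_n$. Put $N=n\rho^2$ and $\ell_0=\ell(P_0)$, so that $d\le4N$ and $nb^2\le N$.

Lemma 5(e) gives $\ell_0\to0$. Since $d'\le d=nP_0|T^{P_0}|_0^2\le n\ell_0$, we get $\rho\to0$. Since $C_\infty$ has infinite rank, $d\to\infty$, and hence $N\to\infty$.

**Step 1: representing the noise.** Apply Lemma 8 with
$$Q=P_*,\qquad\delta=\rho,\qquad\epsilon=\sup\{\ell(P_*|_A):P_*(A^c)\le\rho\},\qquad\eta=(\epsilon+\rho)^{1/4}.$$
By (A3) and Lemma 5(e), $\epsilon\to0$. Hence $\eta\to0$ and $\epsilon/\eta^2\to0$. Lemma 5(b,c) gives $d(P_*)\le Kd+o(N)$ for each fixed $K>1$. In (8), let $n\to\infty$ and then $K\downarrow1$. We obtain
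$$\mathcal E\le d+o(N).\tag{9}$$
Also $\Pr(\|g\|_\infty>\eta+\epsilon)=O(\rho^{1/2})$. Thus
$$\|g\|_\infty=o_P(1),\qquad P_*g^2=O_P(\rho^2).\tag{10}$$

**Step 2: comparison with the linear solution.** Put
$$u=H_0^{-1}\xi,\qquad v=\langle u,T^{P_*}\rangle,\qquad v_0=\langle u,T^{P_0}\rangle .$$
Then $\operatorname{Cov}u\le H_0^{-1}$ and $E\langle u,\xi\rangle=E\langle u,H_0u\rangle=d$. By Lemma 5(a,c), $E\langle u,H_*u\rangle\le Kd+c_K\ell_0nb^2$ for every $K>1$. Expanding the squares and using (7) and (9),
$$E\big[\|a-u\|^2+nP_*(g-v)^2\big]=\mathcal E-2E\langle u,\xi\rangle+E\langle u,H_*u\rangle=o(N).\tag{11}$$

For fixed $x$, the variable $v(x)$ is a sum of independent centered terms bounded by $\ell_0$. Its variance is at most $s_x^2:=|T^{P_*}(x)|_0^2\le\ell_0$. Take $\lambda=\ell_0^{-1/2}$, which is eventually at least $2$. The bound $e^y\le1+y+y^2$ for $|y|\le1$ gives
$$Ee^{\pm\lambda v(x)}\le e^{\lambda^2s_x^2}\le1+2\lambda^2s_x^2 .$$
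Since $|y|^3e^{|y|}\le C\lambda^{-3}(\cosh\lambda y-1)$, it follows that $E|v(x)|^3e^{|v(x)|}\le C\ell_0^{1/2}s_x^2$. By Lemma 5(b,c), $n\int s_x^2\,dP_*=\operatorname{tr}(nC_*H_0^{-1})=O(N)$. Therefore
$$E\,P_*(|v|^3e^{|v|})=o(\rho^2).\tag{12}$$

**Step 3: expansion of the mode.** Work on the event $\|g\|_\infty\le1/2$, whose probability tends to one. By (3) and (7), the law $Q=(1+g)P_*$ satisfies $(\theta_*+a)+nQT=\Gamma(\hat\theta)$. Apply Lemma 6(a) with $\theta=\theta_*+u$, and then Lemma 6(b). By (10)–(12),
$$h^2(Q,\hat P)\le KL(Q\|\hat P)=o_P(\rho^2).$$
By (10) and (11) again, $\sqrt{\hat p}=\sqrt{p_*}\,(1+v/2)+o_P(\rho)$ in $L^2(\mu)$.

We now replace $v\sqrt{p_*}$ by $v_0\sqrt{p_0}$. First, $E\|v(\sqrt{p_*}-\sqrt{p_0})\|_2^2\le\ell_0b^2$. Second, on block $j$ we have $v-v_0=\langle u,P_{0,j}T-P_{*,j}T\rangle$. The second vector is $\frac12\|P_{0,j}-P_{*,j}\|_1$ times an average of elements of $\mathcal D_n$. So $EP_0(v-v_0)^2\le\ell_0b^2$. Hence
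$$\sqrt{\hat p}-\sqrt{p_0}=(\sqrt{p_*}-\sqrt{p_0})+\tfrac12v_0\sqrt{p_0}+o_P(\rho)\quad\text{in }L^2(\mu).\tag{13}$$

The cross term in the squared norm of (13) is $\langle u,t\rangle$, where $t=\int(\sqrt{p_*}-\sqrt{p_0})\sqrt{p_0}\,T^{P_0}d\mu$. By Cauchy–Schwarz, $\langle t,y\rangle^2\le b^2\langle y,C_0y\rangle$ for all $y$. So $E\langle u,t\rangle^2\le|t|_0^2\le b^2/n=o(\rho^4)$.

Next, $nP_0v_0^2=\|\sum_iY_i\|^2$, where $Y_i=(nC_0)^{1/2}H_0^{-1}\xi_i$. These vectors are independent and centered, with $\|Y_i\|^2\le\ell_0$. Their covariances sum to $L^2$, where $L=nC_0H_0^{-1}$. So $nP_0v_0^2$ has mean $\operatorname{tr}L^2=d'$, and its variance is at most
$$\sum_iE\|Y_i\|^4+2\operatorname{tr}L^4\le(\ell_0+2)d'=o(N^2).$$
With (13), this proves the first formula in (1).

**Step 4: the posterior.** Convexity of $h^2$ and (4) give
$$nh^2(\bar P,P_0)\le2nh^2(\hat P,P_0)+\tfrac12d(\bar P)=O_P(N)+\tfrac12d(\bar P).$$
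Lemma 5(b,c) gives $d(\bar P)\le Kd+c_K\ell_0nh^2(\bar P,P_0)$ for every $K>1$. Since $\ell_0\to0$, these two inequalities imply
$$d(\bar P)\le d+o_P(N),\qquad h(\bar P,P_0)=O_P(\rho).$$
By Lemma 5(e), $\ell(\bar P)=o_P(1)$. Exchanging $P_0$ and $\bar P$ in Lemma 5(b,c) then gives $d\le d(\bar P)+o_P(N)$.

Both ends of (4) therefore equal $d/(4n)+o_P(\rho^2)$. With $r=E_\pi\sqrt{p_\theta}$, this shows that
$$\|r-\sqrt{\hat p}\|_2^2=E_\pi h^2(P_\theta,\hat P)-\mathcal V=o_P(\rho^2).$$
Consequently
$$E_\pi h^2(P_\theta,P_0)=\|r-\sqrt{p_0}\|_2^2+\mathcal V=b^2+\frac{d'}{4n}+\frac d{4n}+o_P(\rho^2).$$
By (5), the posterior variances of $h(P_\theta,P_0)$ and $h(P_\theta,\hat P)$ are at most $1/(4n)=o(\rho^2)$. Chebyshev's inequality gives the remaining assertions. ∎

## 7. Proof of Theorem 2

In this section, implicit constants depend only on $\sigma$. Put $R=E_\pi h^2(P_\theta,P_0)$.

**Step 1: reduction to the mode.** We claim that, for every data set,
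$$R\asymp h^2(\hat P,P_0)+d/n.\tag{14}$$
By (4), $d(\bar P)\lesssim n\mathcal V\le nR$. Hence $h^2(\hat P,P_0)\le2R+d(\bar P)/(2n)\lesssim R$. Lemma 5(b,c) also gives $d\lesssim d(\bar P)+nh^2(\bar P,P_0)\lesssim nR$.

Conversely, convexity of $J$, (4) and Lemma 5(b,c) give
$$d(\bar P)\le Kd(\hat P)+\sigma^2d(\bar P)/\log K .$$
Take $K=e^{1+2\sigma^2}$. Then $d(\bar P)\lesssim d(\hat P)\lesssim d+nh^2(\hat P,P_0)$. Since $R\le2h^2(\hat P,P_0)+d(\bar P)/(2n)$, the claim follows.

**Step 2: a uniform bound on the noise.** Define
$$S(\theta,\theta')=\langle\Gamma(\theta)-\Gamma(\theta'),\theta-\theta'\rangle=\|\theta-\theta'\|^2+nJ(P_\theta,P_{\theta'}),$$
$$Z(\xi,\theta')=\sup_{\theta\in\ell^2}\big\{|\langle\xi,\theta-\theta'\rangle|-\tfrac14S(\theta,\theta')\big\}\ge0 .$$
We claim that, for every nonrandom $\theta'\in\ell^2$,
$$EZ(\xi,\theta')\lesssim d+nh^2(P_{\theta'},P_0).\tag{15}$$

Let $Q=P_{\theta'}$. Apply Lemma 8 to the feature map $T/c$, where $c^2=\max(1,2^9\sigma^2)$, with $\delta=1$, $\eta=1/8$, $\epsilon=2^{-9}$ and $K=4$. This scaling does not increase $d(Q)$. Scaling back, we get (7) with $|g|\le1/4$ and
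$$E[\|a\|^2+nQg^2]\lesssim d(Q)+nh^2(Q,P_0)\lesssim d+nh^2(Q,P_0).$$

Let $f=\log(p_\theta/q)$ and $Q_\pm=(1\pm4g)Q$. Since $KL(Q_\pm\|Q)\le16Qg^2$,
$$0\le KL(Q_\pm\|P_\theta)\le16Qg^2+KL(Q\|P_\theta)\mp4Q(gf).$$
By (7), $\langle\xi,\theta-\theta'\rangle=\langle a,\theta-\theta'\rangle+nQ(gf)$. Therefore $Z(\xi,\theta')\le\|a\|^2+4nQg^2$, which proves (15).

**Step 3: the upper bound.** By (3), $S(\hat\theta,\theta_*)=\langle\xi,\hat\theta-\theta_*\rangle$. So
$$4nh^2(\hat P,P_*)\le S(\hat\theta,\theta_*)\le\tfrac43Z(\xi,\theta_*).$$
Now (14) and (15) give $ER\lesssim\rho^2$. Markov's inequality gives the upper tail bound.

**Step 4: the lower bound.** Take an independent copy $X'$ of the data, with associated $\xi',\hat\theta',R'$. Put $Z_1=Z(\xi,\hat\theta')$ and $Z_2=Z(\xi',\hat\theta)$. By (14) and (15),
$$E[Z_1\mid X']\lesssim nR',\qquad E[Z_2\mid X]\lesssim nR.\tag{16}$$
By (3), $S(\hat\theta,\hat\theta')=\langle\xi-\xi',\hat\theta-\hat\theta'\rangle$. Hence $S(\hat\theta,\hat\theta')\le2(Z_1+Z_2)$. For $\Sigma=S(\hat\theta,\theta_*)+S(\hat\theta',\theta_*)$, equation (3) also gives
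$$\Sigma=S(\hat\theta,\hat\theta')+\langle\xi,\hat\theta'-\theta_*\rangle+\langle\xi',\hat\theta-\theta_*\rangle\le3(Z_1+Z_2)+\tfrac14\Sigma .$$
So $nh^2(\hat P,P_*)\le\Sigma/4\le Z_1+Z_2$. The triangle inequality and (14) yield
$$n\rho^2\lesssim nR+Z_1+Z_2.\tag{17}$$
Taking expectations and using (16) gives $\rho^2\lesssim ER$.

For the lower tail we may assume $d>0$. Let $q=\Pr(R\le t\rho^2)$. Integrate (17) over the event $\{R\le t\rho^2,\ R'\le t\rho^2\}$. By (16), $q^2\lesssim tq$, so $q\lesssim t$.

Finally, (5), Chebyshev's inequality and (14) give
$$\pi\big(h(P_\theta,P_0)\le\sqrt R/2\big)\lesssim\frac1{nR}\lesssim\frac1d .$$
Taking $t=4/M^2$ completes the proof. ∎

## 8. Proofs of the corollaries

**Proof of Corollary 3.** Put $\tau=\alpha+1/2$, $s=n^{-1/(2\tau)}$ and $w_0=\log p_0$. Let $I^\tau$ denote fractional integration. The RKHS consists of the functions $q+I^\tau f$, with $f\in L^2$ and $q$ a polynomial of degree at most $\lceil\alpha\rceil$. Its norm is equivalent to the infimum of $\|q\|_\infty+\|f\|_2$ over such representations.

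*Variance.* The singular values of $I^\tau$ on $L^2[0,1]$ are of order $k^{-\tau}$ [16]. The density $p_0$ is bounded above and below. Centering and the polynomial part are finite-rank perturbations. Hence $\lambda_k\asymp k^{-2\tau}$, and $(d_n+d_n')/n\asymp s^{2\alpha}$.

*Upper bound on the bias.* If $\beta\ge\tau$, replace $\beta$ by a number in $(\alpha,\tau)$. Extend $w_0$ to $\mathbb R$ and convolve it with a smooth kernel of high order and bandwidth $s$. The result $w$ satisfies
$$\|w-w_0\|_\infty\lesssim s^\beta,\qquad\|w^{(k)}\|_\infty\lesssim1+s^{\beta-k}.$$
Let $m=\lceil\tau\rceil$, $\chi=\tau-m+1\in(0,1]$, $\kappa=(\beta-m+1)_+<\chi$ and $G=w^{(m-1)}$. Then
$$|G(t)-G(t-r)|\lesssim s^{\beta-m+1}\min\{r/s,(r/s)^\kappa\}.$$
By Taylor's formula, $w$ equals $I^\tau I^{1-\chi}G'$ plus a polynomial of degree at most $m-1$ with coefficients $O(s^{\beta-\tau})$. If $\chi=1$, then $\|G'\|_\infty\lesssim s^{\beta-\tau}$. If $\chi<1$, integration by parts gives
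$$\int_0^tr^{-\chi}G'(t-r)\,dr=\frac{G(t)-G(0)}{t^\chi}+\chi\int_0^t\frac{G(t)-G(t-r)}{r^{\chi+1}}\,dr=O(s^{\beta-\tau}).$$
Thus $\|w\|_{\mathbb H}\lesssim s^{\beta-\tau}$. By (2),
$$\|\theta_*\|\lesssim s^{\beta-\tau},\qquad b_n^2\le KL(P_0\|P_*)\lesssim s^{2\beta}.\tag{18}$$
This proves part 1. It also shows that the bias is negligible when $\beta>\alpha$.

*Part 2.* Take a compactly supported orthonormal wavelet $\psi$ with more than $m+1$ derivatives and vanishing moments. Let $\Psi_j$ be the sum of those $\psi(2^j\cdot-k)$ that are supported in $(0,1)$. Set $w_0=c+\sum_{j\ge0}2^{-j\beta}\Psi_j$, where $c$ normalizes $e^{w_0}$. Since $\beta$ is not an integer, $w_0\in C^\beta$. For large $j$ we have $\|\Psi_j\|_\infty\lesssim1$ and $\int w_0\Psi_j\asymp2^{-j\beta}$.

The $m$-fold primitive of $\Psi_j$ is supported in $[0,1]$ and is $O(2^{-jm})$. Plancherel's theorem and Hölder's inequality give $\int|\omega|^{-2\tau}|\hat\Psi_j(\omega)|^2d\omega\lesssim2^{-2j\tau}$. Since $\Psi_j$ annihilates the polynomial part,
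$$\Big|\int w\Psi_j\Big|\lesssim2^{-j\tau}\|w\|_{\mathbb H}\qquad\text{for all }w\in\mathbb H .$$
For $f=\log(p_*/p_0)$, we have $P_0|f|=KL(P_0\|P_*)+2P_0f_+\le KL(P_0\|P_*)+2b_n$. Using (18),
$$b_n+s^{2\beta}\gtrsim\Big|\int f\Psi_j\Big|\ge c_12^{-j\beta}-c_22^{-j\tau}s^{\beta-\tau}.$$
Choose $j$ with $s/(2L)<2^{-j}\le s/L$, for a large constant $L$. This gives $b_n\gtrsim s^\beta$.

*Part 3.* The covariance eigenfunctions of Brownian motion in $L^2(P_0)$ solve $-\lambda y''=p_0y$ with $y(0)=y'(1)=0$. Weyl's law gives $\lambda_k\sim A^2/(\pi k)^2$, where $A=\int_0^1\sqrt{p_0}$. Finite-rank perturbations preserve this. Comparison with integrals gives $d_n\sim A\sqrt n/2$ and $d_n'\sim A\sqrt n/4$. Since the bias is negligible, $\rho_n^2\sim3A/(16\sqrt n)$. ∎

**Proof of Corollary 4.** Since $p_0$ is bounded above and below, $\lambda_k\asymp e^{-k}$. So $d_n$ and $d_n'$ both equal $\log n+O(1)$. By (2), $nb_n^2=O(1)$. Hence $\rho_n^2\sim(\log n)/(2n)$.

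The event $\{\|W\|_\infty<\varepsilon\}$ contains $\bigcap_k\{e^{-k/2}|Z_k|\le\varepsilon/(3k^2)\}$ and is contained in $\bigcap_k\{e^{-k/2}|Z_k|\le\varepsilon\}$. For both events, minus the logarithm of the probability is asymptotic to
$$\sum_k\big(\log(1/\varepsilon)-k/2\big)_+\sim\log^2(1/\varepsilon).$$
The approximation term in $\varphi$ is bounded, so $\varphi(\varepsilon)\sim\log^2(1/\varepsilon)$. Solving $\varphi(\varepsilon_n)=n\varepsilon_n^2$ and $\varphi(\zeta_n)=Cn\varepsilon_n^2$ gives the stated values. ∎
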